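\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thm}{Main Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\NN}{\mathsf N}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\dd}{\mathfrak d}

\begin{document}

\title[Mixing of a wave between heat baths]{Exponential mixing for nonlinear wave equation between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional nonlinear wave equation, coupled at its endpoints to Langevin heat baths of arbitrary temperatures, has a unique steady state and is exponentially mixing. The potential is any confining polynomial of degree at least four. The interior dynamics is Hamiltonian, and the solutions have infinite energy. The proof carries over the scheme of nonlinear smoothing and stabilization by localized force from \cite{CXZZ}, and adds a dissipation estimate below the energy space.
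\end{abstract}

\maketitle

\section{Introduction}

We study a nonlinear string whose ends are in contact with two heat baths:
\begin{equation}\label{eq}
\begin{cases}
\partial_t^2u-\partial_x^2u+V'(u)=0,\quad x\in(0,1),\\
\phantom{-}\partial_xu(t,0)=\gamma_0\,\partial_tu(t,0)-\sqrt{2\gamma_0T_0}\,\dot W_0(t),\\
-\partial_xu(t,1)=\gamma_1\,\partial_tu(t,1)-\sqrt{2\gamma_1T_1}\,\dot W_1(t).
\end{cases}
\end{equation}
Here $\gamma_i$ are friction coefficients, $T_i$ are temperatures, and $W_0,W_1$ are independent standard Brownian motions. Neither friction nor noise acts in the interior. Intervals of other lengths reduce to this one by scaling.

When $T_0\ne T_1$, there is no explicit candidate for an invariant measure. A basic problem of nonequilibrium statistical mechanics is to show that a {\it steady state} nevertheless exists, is unique, and attracts all solutions. This is known for large classes of finite oscillator chains \cite{EPR,RT02,CEHR}. The question for an anharmonic {\it field} was taken up by Rey-Bellet and Thomas \cite{RT05}, who obtained an invariant measure only at equal temperatures. To our knowledge, both existence and uniqueness at different temperatures have remained open for the $\phi^4$ field. We settle the problem for the Langevin baths in \eqref{eq}.

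Our starting point is the work of Chen, Xiang, Zhang and Zhao \cite{CXZZ} on the KdV equation. There, nonlinear smoothing leaves the rough part of a perturbation to the linear damping, and a control hidden in the localized noise removes the rest.

\subsection{Main results}

The following assumptions are in force throughout.

\medskip
\noindent{\bf Setting of model.} {\it $V$ is a real polynomial of even degree $p\ge4$ with positive leading coefficient, and $\gamma_0>0$, $\gamma_1\ge0$, $T_0,T_1>0$.}
\medskip

Multiple wells are allowed, and $\gamma_1=0$ corresponds to a single bath. The velocity is as rough as white noise in $x$, so we describe it by its primitive $m(x)=\int_0^x\partial_tu$. The state $\bu=(u,m)$ belongs to
\[X=\{(u,m)\in C[0,1]^2;\ m(0)=0\},\qquad \|\bu\|=\|u\|_\infty+\|m\|_\infty .\]
Let $X^s$ be the subspace of $s$-H\"older pairs, with the H\"older norm.

\begin{thm}
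Let $\frac{p-1}{2p-1}<s<\frac12$. For every $\bu_0\in X^s$, problem \eqref{eq} has almost surely a unique global solution, which stays in $X^s$. The resulting Markov process has a unique invariant probability measure $\mu$ on $X^s$. Moreover, there are $C,\kappa>0$ such that
\begin{equation}\label{mix}
\|\mathscr D(\bu(t))-\mu\|_L^*\le C(1+\|\bu_0\|_{X^s})e^{-\kappa t},\quad\forall\,\bu_0\in X^s,\ t\ge0,
\end{equation}
where $\mathscr D$ denotes the law and $\|\cdot\|_L^*$ the dual-Lipschitz distance over $X$.
\end{thm}

To describe $\mu$, introduce the reflection coefficients $r_i=\frac{1-\gamma_i}{1+\gamma_i}$, their product $\rho=r_0r_1\in(-1,1)$, and
\[T_+=\frac{(1-r_0^2)T_0+r_0^2(1-r_1^2)T_1}{1-\rho^2},\qquad T_-=\frac{(1-r_1^2)T_1+r_1^2(1-r_0^2)T_0}{1-\rho^2}.\]
Let $\nu_T$ be the product measure on $X$ under which $u(0)$ is distributed by Lebesgue measure, while $u-u(0)$ and $m$ are Brownian motions of variance $T$. The Gibbs measure at temperature $T$ is the normalization of $\exp(-T^{-1}\int_0^1V(u)dx)\,\nu_T$.

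\begin{proposition}[Structure of the steady state]\label{structure}
The following assertions hold.
\begin{enumerate}
\item If $T_0=T_1$, then $\mu$ is the Gibbs measure at that temperature.
\item For $\mu$-almost every state, the dyadic quadratic variation of $m\mp u$ on $[0,1]$ equals $2T_\pm$. If $\gamma_1>0$ and $T_0\ne T_1$, then $\mu$ is singular with respect to every Gibbs measure.
\item If $\gamma_0=1$ or $\gamma_1=1$, then \eqref{mix} holds in total variation. Otherwise, the law of the solution issued from $0$ is singular with respect to $\mu$ at all times.
\end{enumerate}
\end{proposition}

\begin{remark}
No smallness is imposed on the nonlinearity or on $T_0-T_1$. Our baths are the continuum form of those commonly attached to chains. They differ from the baths of {\rm\cite{RT05}}, which act through auxiliary variables and damp high frequencies at a vanishing rate. We make no claim about that model.
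\end{remark}

\subsection{Strategy of proof}

We apply the weak Harris theorem of Hairer, Mattingly and Scheutzow \cite{HMS}. Three ingredients are needed.

\begin{itemize}
\item (Dissipation) Suppose a state lies within distance $N^{-\theta}$ of a state of energy $N$, where $\theta=\frac12-\frac1{2p}$. We show that after a fixed time the same is true with $N$ reduced by a fixed factor. Since $\theta<1/2$, the noise spoils this only with probability $O(e^{-cN})$.

\item (Coupling) The difference of two solutions is too rough to be cancelled by a Cameron--Martin shift. Its nonlinear part, however, is Lipschitz. We therefore steer the difference to a decaying linear evolution instead of zero, as in \cite[Section 3.2]{CXZZ} and the earlier papers \cite{LWX,CXZZ25}.

\item (Irreducibility) Local controllability and time reversal allow us to steer every state to one equilibrium.
\end{itemize}

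\begin{remark}
Two steps require arguments that are not in {\rm\cite{CXZZ}}.
\begin{enumerate}
\item No energy inequality is available at the regularity of the solutions. We use a high--low splitting in the spirit of Bourgain {\rm\cite{Bou}}. A direct estimate of its error is too weak for large $p$. We gain by frequency separation, as in the $I$-method {\rm\cite{CKSTT}}, through an iteration on time differences that is driven by the energy flux across characteristics.
\item The noise is white in time, and Girsanov's theorem requires an adapted control. We prescribe the trace at $x=1$ and solve the equation sidewise. By finite speed of propagation, the resulting control at $x=0$ is adapted to $W_0$ once the whole path $W_1$ is given.
\end{enumerate}
\end{remark}

\subsection{Prior works}

\subsubsection{Steady states between heat baths}
Eckmann, Pillet and Rey-Bellet \cite{EPR} constructed steady states of anharmonic chains. Exponential convergence was proved in \cite{RT02} and extended to networks in \cite{CEHR}. These works require the coupling potential to grow at least as fast as the pinning. The lattice version of \eqref{eq} violates this condition. Hairer and Mattingly \cite{HM} showed that breathers then destroy the spectral gap, already for five oscillators with quartic pinning. By the Main Theorem, the continuum does not share this slow relaxation. For fields, Gibbs measures were studied in \cite{MV}, and heat baths in \cite{RT05,Tho}.

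\subsubsection{Mixing and control for wave equations}
Ergodicity in the energy space, with damping and noise in the interior, is treated in \cite{BD,Mar}. Liu, Wei, Xiang, Zhang and Zhao \cite{LWX} allowed localized damping and bounded localized noise, developing the control approach of Shirikyan \cite{Shi}. Liu and Lu \cite{LL} recently handled finitely many Brownian motions with smooth profiles and everywhere positive damping. At infinite energy, unique ergodicity was obtained by Tolomeo \cite{Tol} and Forlano--Tolomeo \cite{FT}, with damping and noise acting on the whole torus.

On the deterministic side, the sidewise method is classical \cite{Cir,Zua93}, and so are the multipliers used below; see, e.g., \cite{Zua90}. Our global control argument is a variant of that of Joly and Laurent \cite{JL}.

\subsection{Organization}
Section~\ref{S2} contains the solution theory and the dissipation estimate. Section~\ref{S3} deals with control. The Main Theorem is proved in Section~\ref{S4}, and Proposition~\ref{structure} in the Appendix.

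\subsection{A guide of notations}\

\noindent{\it $\bullet$ Energy.} Adding a constant to $V$, we assume $V\ge1$. Then $V(u)$ is comparable to $\langle u\rangle^p$, where $\langle u\rangle=1+|u|$. Bold letters denote states. The energy space $\HH=X\cap H^1(0,1)^2$ is compactly embedded in $X$, and
\begin{equation}\label{sup}
E(\bu)=\int_0^1\big(\tfrac12|\partial_xm|^2+\tfrac12|\partial_xu|^2+V(u)\big)dx,\qquad \|u\|_\infty^{(p+2)/2}\lesssim E(\bu).
\end{equation}
The inequality follows by integrating $\partial_x|u|^{p/2+1}$.

\noindent{\it $\bullet$ Space-time.} We write $S_\tau=[0,\tau]\times[0,1]$, and $\partial$ for either $\partial_t$ or $\partial_x$. A {\it ray} is a segment on which $t-x$ or $t+x$ is constant. Integrals over rays are taken in $x$. For a function $\varphi$ on $S_\tau$, set
\[\|\varphi\|_*=\inf\{\|a\|_{L^1(\R)};\ |\varphi(t,x)|\le a(t-x)+a(t+x)\text{ a.e.}\}.\]
By Fubini's theorem,
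\begin{equation}\label{dual}
\|q\varphi\|_{L^1(S_\tau)}\le2\|\varphi\|_*\sup_{\rm rays}\int|q|.
\end{equation}

\noindent{\it $\bullet$ Measures.} $\|\cdot\|_L^*$ is dual to the norm $\|f\|_L=\|f\|_\infty+{\rm Lip}(f)$. For a lower semicontinuous cost $\dd\ge0$ on $X^2$, let $\WW_\dd(\nu,\nu')$ be the infimum of $\int\dd\,d\pi$ over couplings $\pi$ of $\nu,\nu'$. For any such $\pi$ and any Markov kernel $P$, we have by \cite[Theorem 4.8]{Vil}
\begin{equation}\label{convex}
\WW_\dd(\nu P,\nu'P)\le\int\WW_\dd(P(\bu,\cdot),P(\bu',\cdot))\,d\pi .
\end{equation}

\section{Preliminary on characteristics and dissipation of rough solutions}\label{S2}

With $\theta=\frac12-\frac1{2p}$, define
\[\mathcal A_N=\{\bz+\bv;\ \|\bz\|\le N^{-\theta},\ \bv\in\HH,\ E(\bv)\le N\}.\]
The aim of this section is the following deterministic estimate. The {\it input} $b$ stands for the boundary forcing, and is defined in \eqref{bc} below.

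\begin{proposition}[Dissipation]\label{diss}
There exist $\lambda\in(0,1/2]$, an even integer $t_*\ge4$, $\varepsilon>0$ and $N_*\ge1/\lambda$ with the following property. Let $N\ge N_*$ and $\bu_0\in\mathcal A_N$, and let $b$ be a sum of two inputs on $[0,t_*]$,
\begin{equation}\label{input}
b=b^\sharp+b^\flat,\qquad\|b^\sharp\|_\infty\le\varepsilon N^{-\theta},\qquad\|\partial_tb^\flat\|_{L^2}\le\varepsilon N^{1/2}.
\end{equation}
Then the nonlinear solution exists on $[0,t_*]$, and
\[\|u\|_{L^\infty(S_{t_*})}^{(p+2)/2}\lesssim N,\qquad\bu(t_*)\in\mathcal A_{\lambda N}.\]
\end{proposition}

\subsection{Characteristics and nonlinear smoothing}\label{S21}

Let $u\in C(S_\tau)$ satisfy $\partial_t^2u-\partial_x^2u+F=0$ in distributions, with a bounded {\it source} $F$. By d'Alembert's formula, there are $f,g\in C[-1,\tau]$ such that
\begin{equation}\label{dal}
u(t,x)=f(t-x)+g(t+x-1)-\frac12\iint_{S_\tau\cap\{|x'-x|<t-t'\}}F(t',x')\,dt'dx'.
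\end{equation}
The Riemann invariants $\phi_\pm=\frac12(\partial_tu\mp\partial_xu)$ are
\begin{equation}\label{riem}
\begin{aligned}
\phi_+(t,x)&=f'(t-x)-\tfrac12\textstyle\int_0^{t\wedge x}F(t-\sigma,x-\sigma)\,d\sigma,\\
\phi_-(t,x)&=g'(t+x-1)-\tfrac12\textstyle\int_0^{t\wedge(1-x)}F(t-\sigma,x+\sigma)\,d\sigma.
\end{aligned}
\end{equation}
Their restrictions to horizontal and vertical segments are derivatives of continuous functions. Hence the state $\bu\in C([0,\tau];X)$ is well defined. So is the input $b=(b_0,b_1)\in C([0,\tau];\R^2)$, through $b(0)=0$ and
\begin{equation}\label{bc}
\phi_+(t,0)=r_0\phi_-(t,0)+b_0'(t),\qquad\phi_-(t,1)=r_1\phi_+(t,1)+b_1'(t).
\end{equation}
If $\gamma_1=0$, we admit only inputs with $b_1=0$. Problem \eqref{eq} means that
\[F=V'(u),\qquad b_i=c_iW_i,\qquad c_i^2=\frac{2\gamma_iT_i}{(1+\gamma_i)^2}=\frac{(1-r_i^2)T_i}2 .\]
Solutions with $F=0$ are called {\it free}.

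\begin{lemma}\label{lin}
Any $\bu_0\in X$, input $b$ and bounded source $F$ determine a unique solution on $S_\tau$. It has the following properties.
\begin{enumerate}
\item $\|\bu(t)\|\le C_0\|\bu_0\|+C_\tau\big(\|b\|_\infty+\int_0^t\|F\|_\infty\big)$, where $C_0\ge1$ does not depend on $\tau$.
\item If $\bu_0\in\HH$ and $b\in H^1$, then $\bu\in C([0,\tau];\HH)$, the boundary values of $\phi_\pm$ are in $L^2$, and
$\|\partial u\|_*\le C_\tau(\|\bu_0\|_\HH+\|b'\|_{L^2}+\|F\|_{L^1(S_\tau)})$.
\item If $\bu_0=0$ and $b=0$, then $\|\partial u\|_{L^\infty(S_t)}\le C_\tau\sup_{{\rm rays}\subset S_t}\int|F|$ for $t\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
The initial state determines $(f,g)$ on $[-1,0]$, up to an irrelevant constant $(c,-c)$. For $t>0$, condition \eqref{bc} reads
\begin{equation}\label{rec}
\begin{aligned}
f'(t)&=r_0g'(t-1)+b_0'(t)-\tfrac{r_0}2\textstyle\int_0^{t\wedge1}F(t-\sigma,\sigma)\,d\sigma,\\
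g'(t)&=r_1f'(t-1)+b_1'(t)-\tfrac{r_1}2\textstyle\int_0^{t\wedge1}F(t-\sigma,1-\sigma)\,d\sigma.
\end{aligned}
\end{equation}
This determines $f,g$ on successive unit intervals. If $b=0$ and $F=0$, their oscillations on these intervals decay geometrically, because $|\rho|<1$. This accounts for $C_0$. In general, $f'$ and $g'$ are finite combinations of translates of their initial values, of $b'$, and of integrals of $F$ over rays. The remaining bounds then follow from \eqref{dal} and \eqref{riem}.
\end{proof}

By (1) and the contraction principle, the nonlinear problem has a unique local solution. It depends continuously on $(\bu_0,b)$, and it continues as long as $u$ stays bounded. By (3), it differs from the free solution by a Lipschitz function. This is the {\it nonlinear smoothing} for \eqref{eq}. In particular, $X^s$ is preserved when $b\in C^s$.

Equations \eqref{dal} and \eqref{rec} close on each region $\{t-x\le t_0\}$, $t_0\ge0$. Therefore
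\begin{equation}\label{causal}
u|_{\{t-x\le t_0\}}\ \text{ depends only on }\bu_0,\ b_0|_{[0,t_0]}\text{ and }b_1 .
\end{equation}

\subsection{Energy and flux estimates}

A {\it roof} in $S_\tau$ is a function $\psi(x)=\min\{\tau',\max\{0,t_0\pm x\}\}$ with $\tau'\in[0,\tau]$ and $t_0\in\R$. Every ray and every horizontal segment in $S_\tau$ lies on the graph of a roof. Put $\Omega_\psi=\{0\le t\le\psi(x)\}$.

\begin{lemma}\label{energy}
Let $v$ be a solution on $S_\tau$ with $\bv(0)\in\HH$, input $b\in H^1$ and source $V'(v)-G$, where $G$ is continuous. Set
\[\mathcal R=\sup_\psi\Big(\Big|\iint_{\Omega_\psi}G\,\partial_tv\Big|+\Big|\iint_{\Omega_\psi}(1-x)G\,\partial_xv\Big|\Big)+\|Gv\|_{L^1(S_\tau)}.\]
There are $C_1\ge1$ and $\kappa_1>0$, independent of $\tau$, such that
\begin{align}
\Gamma(\tau):=\sup_\psi\int_0^1V(v(\psi(x),x))\,dx&\le C_1\big(E(\bv(0))+\|b'\|_{L^2}^2+\mathcal R\big),\label{flux}\\
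E(\bv(t))&\le C_1\big(e^{-\kappa_1t}E(\bv(0))+1+\|b'\|_{L^2}^2+\mathcal R\big).\label{decay}
\end{align}
\end{lemma}

\begin{proof}[\bf Proof]
Let $\phi_\pm$ be the Riemann invariants of $v$. Put $e=\phi_+^2+\phi_-^2+V(v)$ and $j=\phi_+^2-\phi_-^2$. From \eqref{riem},
\[\partial_te+\partial_xj=G\,\partial_tv,\qquad\partial_tj+\partial_x(e-2V(v))=-G\,\partial_xv .\]
Let $\mathcal D(t)$ be the sum of $\phi_+^2+\phi_-^2$ over the endpoints with $\gamma_i>0$. At these endpoints $|r_i|<1$, while $\partial_xv=j=0$ at an endpoint with $\gamma_i=0$. Hence \eqref{bc} gives
\begin{equation}\label{bdry}
j(t,0)-j(t,1)\le-c\mathcal D+C|b'|^2.
\end{equation}
Integrate the first identity over $\Omega_\psi$. Since $e-\psi'j\ge V(v)$, we get \eqref{flux}.

Next, $I=\int_0^1\big((1-x)j+\frac38v\,\partial_tv\big)dx$ satisfies $|I|\lesssim E$ and
\[I'\le-\int_0^1\Big(\tfrac18|\partial_tv|^2+\tfrac78|\partial_xv|^2+\tfrac38vV'(v)-V(v)\Big)+C\mathcal D+C\|v\|_\infty^2+\int_0^1G\big(\tfrac38v-(1-x)\partial_xv\big).\]
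As $p\ge4$, we have $\frac38vV'-V\ge cV-C$. Also $\|v\|_\infty^2\lesssim E^{2/3}$ by \eqref{sup}. For small $\alpha>0$, the function $\mathcal E=E+\alpha I$ is thus comparable to $E$, and
\[\mathcal E'\le-\kappa_1\mathcal E+C(1+|b'|^2)+\varrho',\qquad\text{where }\varrho(0)=0,\quad|\varrho|\le\mathcal R.\]
Gronwall's inequality for $\mathcal E-\varrho$ yields \eqref{decay}.
\end{proof}

\subsection{Proof of dissipation}

\begin{proof}[\bf Proof of Proposition~\ref{diss}]
Let $k_0=0$ and $k_{i+1}=p(k_i+1)$. Set
\[K=k_{p/2+1},\qquad\lambda=(2^{K+1}C_0)^{-1/\theta}.\]
Choose $t_*$ so that $2C_1e^{-\kappa_1t_*}\le\lambda/4$. Then choose $\varepsilon$ so that $4C_1\varepsilon^2\le\lambda/4$ and $C_{t_*+1}\varepsilon\le C_0$, with $C_{t_*+1}$ from Lemma~\ref{lin}(1). Implicit constants below may depend on these choices but not on $N$, which is large. Write
\[\delta=N^{-\theta}=N^{-\frac12+\frac1{2p}},\qquad h=N^{-1+\frac1p}.\]
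The proof is divided into four steps.

\medskip
{\it Step 1 (splitting).} Write $\bu_0=\bz_0+\bv_0$ as in the definition of $\mathcal A_N$. Let $z^0$ be the free solution with data $\bz_0$ and input $b^\sharp$, the latter continued as a constant after $t_*$. Then $\|\bz^0(t)\|\le2C_0\delta$ on $[0,t_*+1]$. Define
\begin{equation}\label{z}
z(t)=\frac1h\int_h^{2h}\sum_{i=0}^K(-1)^i\binom Ki z^0(t+i\sigma)\,d\sigma,\qquad t\le t_*.
\end{equation}
This is a free solution, and $\|\bz(t)\|\le2^{K+1}C_0\delta=(\lambda N)^{-\theta}$.

The function $z^0-z$ is a combination of time averages of $z^0$ over intervals of length at least $h$. Its profiles $f,g$ and its input are therefore Lipschitz, with constant $O(\delta/h)=o(N^{1/2})$. Its supremum is $O(\delta)$. As long as $u$ exists, we can thus write
\[u=z+v,\qquad v=y+w.\]
Here $y$ is a free solution with $E(\mathbf y(0))\le2N$, whose input $\tilde b$ satisfies $\|\tilde b'\|_{L^2}\le2\varepsilon N^{1/2}$. The function $w$ has zero data, zero input and source $V'(u)$. Lemma~\ref{energy} applies to $v$, with input $\tilde b$ and $G=V'(u-z)-V'(u)$.

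In Steps 2 and 3 we assume that $u$ exists on $S_\tau$, where $\tau\le t_*$, and that
\begin{equation}\label{boot}
\Gamma(\tau)\le4C_1N .
\end{equation}

\medskip
{\it Step 2 (high-order differences).} Extend $u,z,y,w$ to $t<0$ by their values at $t=0$, and put $F=\mathbf 1_{t\ge0}V'(u)$. By a {\it delay} of $\varphi$ we mean $\varphi(t-t_0,x)$ with $t_0\ge0$. For functions vanishing on $t<0$, delays do not increase $\|\cdot\|_*$. If $Q$ is a product of $l\le p$ delays of $\langle u\rangle$, then \eqref{boot}, H\"older's inequality and \eqref{dual} give
\begin{equation}\label{weight}
\sup_\psi\int_0^1Q(\psi(x),x)\,dx\lesssim N^{l/p},\qquad\|Q\varphi\|_{L^1(S_\tau)}\lesssim N^{l/p}\|\varphi\|_* .
\end{equation}
Hence, by Lemma~\ref{lin},
\begin{equation}\label{yw}
\|\partial y\|_*\lesssim N^{1/2},\qquad\|\partial w\|_\infty\lesssim N^{1-1/p}.
\end{equation}

Fix $\sigma\in[h,2h]$. Let $\Delta\varphi(t)=\varphi(t)-\varphi(t-\sigma)$ and $J_k=\|\Delta^kF\|_{L^1(S_\tau)}$. The function $\Delta^kw$ has zero data, zero input and source $\Delta^kF$. Moreover, $\Delta\varphi$ is an integral of delays of $\partial_t\varphi$ over an interval of length $\sigma$. Lemma~\ref{lin}(2), \eqref{yw} and $\delta\le hN^{1/2}$ thus imply
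\begin{equation}\label{diff}
\|\Delta^k\partial w\|_*\lesssim J_k,\qquad\|\Delta^{k+1}u\|_*\lesssim h(N^{1/2}+J_k).
\end{equation}

Apply $\Delta^{p(k+1)}$ to a product of at most $p$ factors and expand by the discrete Leibniz rule. In every term, some factor carries at least $k+1$ differences. Consequently, for $t\ge2p(k+1)h$, the function $|\Delta^{p(k+1)}F|$ is bounded by a sum of terms $CQ|\varphi|$, where $l=p-2$ and $\varphi$ is a delay of $\Delta^{k+1}u$. The remaining times contribute $O(hN^{1-1/p})=O(1)$ to its $L^1$ norm. By \eqref{weight} and \eqref{diff},
\[J_{p(k+1)}\lesssim1+N^{1-2/p}h(N^{1/2}+J_k)\lesssim N^{\frac12-\frac1p}+N^{-\frac1p}J_k .\]
We start from $J_0\lesssim N^{1-1/p}$ and iterate $p/2$ times. For $k=k_{p/2}$, this gives $J_k\lesssim N^{1/2-1/p}$. Hence, uniformly in $\sigma$,
\begin{equation}\label{gain}
\|\Delta^{k+1}\partial w\|_*\lesssim N^{\frac12-\frac1p},\qquad\|\Delta^{k+1}u\|_*\lesssim N^{-\frac12+\frac1p}.
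\end{equation}

\medskip
{\it Step 3 (the error term).} We claim that $\mathcal R\lesssim N^{1-1/p}$. By Taylor's formula,
\[|G|\lesssim\delta\langle u\rangle^{p-2},\qquad|G+zV''(u)|\lesssim\delta^2\langle u\rangle^{p-3}.\]
So \eqref{weight} and \eqref{yw} yield
\[\|Gv\|_{L^1}\lesssim N^{1-\frac1p},\qquad\|G\,\partial y\|_{L^1}\lesssim N^{1-\frac3{2p}},\qquad\|(G+zV''(u))\partial w\|_{L^1}\lesssim N^{1-\frac3p}.\]
It remains to bound $\iint_{\Omega_\psi}\zeta z\Psi$, where $\Psi=V''(u)\partial w$ and $\zeta$ is $1$ or $1-x$. Note that $\Psi=0$ for $t<0$. By \eqref{z} and a change of the time variable,
\begin{equation}\label{parts}
\iint_{\Omega_\psi}\zeta z\Psi=\frac1h\int_h^{2h}\iint\zeta\,z^0\,\Delta^K(\mathbf 1_{\Omega_\psi}\Psi)\,dt\,dx\,d\sigma .
\end{equation}

On $\Omega_\psi$, the last factor equals $\Delta^K\Psi$. Since $K=p(k+1)$, in each term of its expansion at least $k+1$ differences fall on a factor $u$ or on $\partial w$. By \eqref{weight}, \eqref{yw} and \eqref{gain}, the two cases give
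\[\|\Delta^K\Psi\|_{L^1(S_\tau)}\lesssim N^{1-\frac3p}N^{1-\frac1p}N^{-\frac12+\frac1p}+N^{1-\frac2p}N^{\frac12-\frac1p}\lesssim N^{\frac32-\frac3p}.\]
Outside $\Omega_\psi$, that factor only involves the values of $\Psi$ on $\{\psi(x)-2Kh\le t\le\psi(x)\}$. Its $L^1$ norm there is $O(hN^{1-2/p}N^{1-1/p})=O(N^{1-2/p})$. As $|z^0|\lesssim\delta$, the integral \eqref{parts} is $O(N^{1-5/(2p)})$. The claim follows.

\medskip
{\it Step 4 (conclusion).} For large $N$, Step 3 and \eqref{flux} improve \eqref{boot} to $\Gamma(\tau)\le3C_1N$. The function $\Gamma$ is continuous and $\Gamma(0)\le2N$. So \eqref{boot} holds for every $\tau\le t_*$ up to which $u$ exists. Then \eqref{decay} and \eqref{sup} give $\|u\|_\infty^{(p+2)/2}\lesssim N$, and the solution reaches $t_*$. Finally,
\[E(\bv(t_*))\le\tfrac\lambda2N+O(N^{1-1/p})\le\lambda N,\qquad\|\bz(t_*)\|\le(\lambda N)^{-\theta}.\qedhere\]
\end{proof}

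The proposition leads to the following measure of the size of a state:
\[\NN(\bu)=\inf\{M\ge1;\ \bu\in\mathcal A_N\text{ for all }N>M\}\in[1,\infty].\]

\begin{lemma}\label{size}
The sets $\mathcal K_M=\{\NN\le M\}$, $M\ge1$, are compact in $X$. For $s$ as in the Main Theorem, $\NN(\bu)\le C(1+\|\bu\|_{X^s})^C$.
\end{lemma}

\begin{proof}[\bf Proof]
Each $\mathcal A_N$ is the closed $N^{-\theta}$-neighborhood of a compact set. Hence $\mathcal K_M=\bigcap_{N>M}\mathcal A_N$ is closed and totally bounded.

Let $a=1+\|\bu\|_{X^s}$. Mollification at scale $\ell$ gives $\bu=\bz+\bv$ with $\|\bz\|\lesssim a\ell^s$ and $E(\bv)\lesssim a^2\ell^{2s-2}+a^p$. Take $a\ell^s=cN^{-\theta}$ with $c$ small. Then $E(\bv)\lesssim a^{2/s}N^{2\theta(1-s)/s}+a^p$. The exponent of $N$ is less than $1$ because $s>\frac{p-1}{2p-1}$.
\end{proof}

\section{Stabilization along trajectory by boundary force}\label{S3}

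For a continuous function $u$ on $[0,\infty)\times[0,1]$, put
\[A(t)=1+\sup\big\{\|u(t')\|_\infty^{(p-2)/2};\ t'\ge0,\ t'\in[0,2]\cup[t-1,t+1]\big\}.\]

\begin{theorem}[Local stabilization]\label{stab}
There are $C,\kappa_2>0$ with the following property. Let $u$ be a global nonlinear solution with data $\bu_0$ and input $b$, and let $\bu_0'\in X$. Then there exist a continuous function $w$, with state $\bw(t)\in X$, and a scalar control $\xi$ such that:
\begin{enumerate}
\item $|\xi(t)|+\|\bw(t)\|\le\|\bu_0'-\bu_0\|\,e^{CA(t)-\kappa_2t}$ for $t\ge0$. If $\rho=0$, then $\bw(t)=0$ for $t\ge4$.
\item If $\sup|w|\le1$, then $u+w$ is the nonlinear solution with data $\bu_0'$ and input $(b_0+\int_0^t\xi,\ b_1)$.
\item For fixed $\bu_0,\bu_0'$, the restriction $\xi|_{[0,t]}$ is a measurable function of $b_0|_{[0,t]}$ and $b_1$.
\end{enumerate}
\end{theorem}

Fix a critical point $a_*$ of $V$. The state $\bu_*=(a_*,0)$ is an equilibrium for the zero input.

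\begin{proposition}[Global controllability]\label{global}
For every $M\ge1$ there is $\tau_M$ such that, for any $\tau\ge\tau_M$, each $\bu_0\in\mathcal K_M$ is steered to $\bu_*$ at time $\tau$ by some continuous input.
\end{proposition}

Both results come from one construction.

\subsection{Control via sidewise evolution}

Let $u$ be continuous on $[0,\infty)\times[0,1]$, and let $d=\|\bu_0'-\bu_0\|$. Define
\[F(w)=V'(u+\chi(w))-V'(u),\qquad\chi(w)=\max\{-1,\min\{w,1\}\}.\]
This is Lipschitz in $w$ with constant $C\langle u\rangle^{p-2}$, and $F(0)=0$. Let $w^0$ be the solution on $S_2$ with data $\bu_0'-\bu_0$, zero input and source $F(w^0)$. By Lemma~\ref{lin}(1) and (3),
\[\|w^0(t)\|_\infty\lesssim d+A(0)^2\int_0^t(t-t')\|w^0(t')\|_\infty\,dt'.\]
Comparison with $\cosh(CA(0)t)$, followed by Lemma~\ref{lin}(1), gives
\begin{equation}\label{w0}
\sup_{t\le2}\|\bw^0(t)\|\le d\,e^{CA(0)}.
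\end{equation}
For $t\ge1$, let $\mathcal T_t$ be the closed triangle with vertices $(t,0)$ and $(t\pm1,1)$.

\begin{lemma}\label{side}
Let $D\in C[0,\infty)$ coincide with $w^0(\cdot,1)$ on $[0,2]$. There is a global solution $w$ with data $\bu_0'-\bu_0$, source $F(w)$ and an input $(B,0)$, such that $w=w^0$ on $\{t-x\le1\}$ and $B=0$ on $[0,1]$. In distributions on $t>1$,
\begin{equation}\label{B}
B'(t)=\frac{D'(t+1)-\rho D'(t-1)}{1+r_1}+\frac12\int_0^1\big[F(w)(t+x,x)+r_0F(w)(t-x,x)\big]dx .
\end{equation}
For $t\ge1$, the restriction $w|_{\mathcal T_t}$ is a measurable function of $D$ and $u|_{\mathcal T_t}$, and
\begin{equation}\label{sidebound}
\sup_{\mathcal T_t}|w|+\|\bw(t)\|\le e^{CA(t)}\sup_{[t-1,t+1]}|D|.
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
On $\{t+x\ge1\}=\bigcup_{t\ge1}\mathcal T_t$, consider the equation
\begin{equation}\label{volt}
w(t,x)=\frac{D(t+1-x)+r_1D(t-1+x)}{1+r_1}+\frac12\int_x^1\int_{|t'-t|<x'-x}F(w)\,dt'dx'.
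\end{equation}
This is d'Alembert's formula with $x$ as the evolution variable. It expresses the wave equation together with the conditions $w=D$ and $\phi_-=r_1\phi_+$ at $x=1$.

On each $\mathcal T_t$, it is a Volterra equation in $x$ with Lipschitz nonlinearity, so Picard iteration gives a unique solution. The supremum $\omega(x)$ of $|w|$ over the section of $\mathcal T_t$ at $x$ satisfies
\[\omega(x)\lesssim\sup_{[t-1,t+1]}|D|+A(t)^2\int_x^1(x'-x)\omega(x')\,dx'.\]
This bounds $w$ as in \eqref{w0}. To bound the second component of $\bw(t)$, differentiate \eqref{volt} in $t$ and integrate in $x$. We obtain \eqref{sidebound}.

The function $w^0$ also solves \eqref{volt} on $\mathcal T_1=\{t-x\le1\le t+x\}$, so the two functions agree there. The open sets $\{t-x<1\}$ and $\{t+x>1\}$ cover the interior of the strip. The two functions therefore glue to a continuous solution, whose right input is zero. Its left input vanishes on $[0,1]$. For $t>1$, formula \eqref{riem} gives
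\begin{align*}
\phi_+(t,0)&=\frac{D'(t+1)}{1+r_1}+\frac12\int_0^1F(w)(t+x,x)\,dx,\\
\phi_-(t,0)&=\frac{r_1D'(t-1)}{1+r_1}-\frac12\int_0^1F(w)(t-x,x)\,dx .
\end{align*}
Now \eqref{B} follows from \eqref{bc}.
\end{proof}

\subsection{Proof of stabilization}

The integral in \eqref{B} is a continuous function. The control can only be rough through $D'(t+1)-\rho D'(t-1)$, and this term vanishes for a free solution with zero input. So we let $D$ evolve freely, apart from a Lipschitz correction that makes its limit zero.

\begin{proof}[\bf Proof of Theorem~\ref{stab}]
Extend $D=w^0(\cdot,1)$ continuously from $[0,2]$ by
\[D(t)=\rho D(t-2)+(3-t)_+\big(D(2)-\rho D(0)\big),\qquad t\ge2.\]
By \eqref{w0} and $|\rho|<1$, we have $|D(t)|\le d\,e^{CA(0)-\kappa_2t}$. If $\rho=0$, then $D(t)=0$ for $t\ge3$.

Take $w$ from Lemma~\ref{side}, and set $\xi=B'$. The numerator in \eqref{B} equals $-(D(2)-\rho D(0))\mathbf 1_{t<2}$. Since $B$ is continuous, it is locally Lipschitz. Assertion (1) follows from \eqref{w0}--\eqref{sidebound}. If $|w|\le1$, then $F(w)=V'(u+w)-V'(u)$, which gives (2). Finally, $D$ is determined by $u|_{\{t-x\le1\}}$, and $\mathcal T_{t_0}\subset\{t-x\le t_0\}$. Hence (3) follows from \eqref{B} and \eqref{causal}.
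\end{proof}

\subsection{Global controllability via time reversal}

\begin{proof}[\bf Proof of Proposition~\ref{global}]
Write $\bu\rightsquigarrow\bu'$ if some nonlinear solution, with a continuous input, goes from $\bu$ to $\bu'$ in a time at least $4$. This relation is transitive. Reversing time in a solution produces a solution with another input, and preserves the Neumann condition when $\gamma_1=0$. Hence
\begin{equation}\label{rev}
(u,m)\rightsquigarrow(u',m')\quad\Longrightarrow\quad(u',-m')\rightsquigarrow(u,-m).
\end{equation}

\medskip
{\it Step 1 (local exact controllability).} Let $u$ be a solution on $[0,\tau]$ with $\tau\ge4$, and extend it as a constant in time. Apply Lemma~\ref{side} with $D(t)=(3-t)_+D(2)$ for $t\ge2$. Then $\bw(t)=0$ for $t\ge4$, and $|w|\le1$ if $d$ is small. So every state in a ball around $\bu(0)$ is steered to $\bu(\tau)$ at time $\tau$. The radius depends only on a bound for $\sup|u|$. In particular, each set $\{\bu;\ \bu\rightsquigarrow\bu'\}$ is open in $X$.

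\medskip
{\it Step 2 (reaching an equilibrium).} Let $\bu_0\in\HH$ and take the zero input. By \eqref{bdry}, the energy is non-increasing and $\phi_\pm(\cdot,0)\in L^2(0,\infty)$. The orbit is thus global, and as $t\to\infty$ it has a limit point in $X$ that belongs to $\HH$.

Let $\bar u$ be the solution issued from that point with zero input. By continuous dependence, its Riemann invariants vanish at $x=0$. Hence $\bar u$ and its time translates have the same Cauchy data at $x=0$. By uniqueness for the analogue of \eqref{volt} based at $x=0$, the function $\bar u$ does not depend on $t$ for $t\ge1$. So the orbit of $\bu_0$ accumulates at an equilibrium $\mathbf e=(\bar u(1),0)$. As $\mathbf e\rightsquigarrow\mathbf e$, Step 1 gives $\bu_0\rightsquigarrow\mathbf e$.

\medskip
{\it Step 3 (connectedness).} On the set $\{(u,0);\ u\in H^1\}$, the relation $\rightsquigarrow$ is symmetric by \eqref{rev}. By Step 2, every element is related to some element. It is therefore an equivalence relation. Its classes are open by Step 1, and the set is connected, so there is only one class. Consequently $\bu_0\rightsquigarrow\bu_*$ for all $\bu_0\in\HH$.

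Now let $\bu_0\in\mathcal K_M$. By Proposition~\ref{diss}, its solution with zero input exists on $[0,4]$. Approximate $\bu_0$ in $X$ by elements of $\HH$. Their solutions are eventually uniformly bounded on $S_4$, so Step 1 steers $\bu_0$ onto one of them. Thus $\bu_0\rightsquigarrow\bu_*$. By Step 1 again, the time can be chosen constant near $\bu_0$, hence bounded on the compact set $\mathcal K_M$. After arrival, the zero input keeps the solution at $\bu_*$.
\end{proof}

\section{Exponential mixing of random equation}\label{S4}

\subsection{Abstract criterion}

We use the following form of \cite[Theorem 4.8]{HMS}, and recall its short proof. Let $\LL\colon X\to[1,\infty]$ and $\dd\colon X^2\to[0,1]$ be lower semicontinuous, and let $P$ be a Markov kernel on $\{\LL<\infty\}$. We use the convention $0\cdot\infty=0$. The hypotheses are as follows.

\begin{itemize}
\item[$(\mathbf L)$] There is $K_0$ such that $P\LL\le\LL/8+K_0$.
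\item[$(\mathbf C)$] If $\dd(\bu,\bu')<1$, then $\WW_\dd(P(\bu,\cdot),P(\bu',\cdot))\le\frac12\dd(\bu,\bu')$.
\item[$(\mathbf S)$] There is $q_0\in[\frac12,1)$ such that $\WW_\dd(P(\bu,\cdot),P(\bu',\cdot))\le q_0$ whenever $\LL(\bu),\LL(\bu')\le8K_0$.
\end{itemize}

\begin{proposition}\label{harris}
Under these hypotheses, there are $C>0$ and $q<1$ such that
\[\WW_\dd(\nu P^j,\nu'P^j)\le Cq^j\int\LL\,d(\nu+\nu'),\quad\forall j\ge0,\]
for all probability measures $\nu,\nu'$ on $\{\LL<\infty\}$.
\end{proposition}

\begin{proof}[\bf Proof]
Choose $\beta>0$ with $q_0(1+2\beta K_0)<1$. Put $l=\LL(\bu)+\LL(\bu')$ and $\tilde\dd=(\dd\,(1+\beta l))^{1/2}$. By the Cauchy--Schwarz inequality and $(\mathbf L)$, the distances between $P(\bu,\cdot)$ and $P(\bu',\cdot)$ satisfy
\[\WW_{\tilde\dd}^2\le\WW_\dd\cdot(1+\beta l/8+2\beta K_0).\]
If $l\ge8K_0$, we use $\WW_\dd\le\dd$ to bound the right side by $\frac{1+4\beta K_0}{1+8\beta K_0}\tilde\dd^2$. If $l<8K_0$, we use $\WW_\dd\le q_0\dd$ to bound it by $q_0(1+2\beta K_0)\tilde\dd^2$. Now iterate with \eqref{convex}, and note that $\dd\le\tilde\dd\lesssim l$.
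\end{proof}

\subsection{Asymptotic dynamics}

From now on $b=(c_0W_0,c_1W_1)$, and $P_t$ denotes the transition kernel.

\begin{lemma}[Exponential moments]\label{mom}
If $\NN(\bu_0)<\infty$, the solution is almost surely global. There is $\eta>0$ such that $\LL=e^{\eta\NN}$ satisfies, for all $n\ge1$, $t\ge0$ and $a>0$,
\begin{equation}\label{moments}
\E\LL(\bu(nt_*))^2\le C\LL(\bu_0),\qquad\E\sup_{[t,t+1]}e^{aA}\le C(a)\LL(\bu_0).
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
Let $\mathcal N_n$ be the infimum of those $M\ge N_*$ for which $b(nt_*+\cdot)-b(nt_*)$ has a decomposition \eqref{input} for every $N>M$. These random variables are identically distributed. We first estimate their tail.

Let $\Phi$ be the standard normal distribution function. Borell's inequality \cite{Bor} states that adding the Cameron--Martin ball of radius $r$ to a set of Gaussian measure $\Phi(\alpha)$ gives a set of measure at least $\Phi(\alpha+r)$. By the Brownian small ball estimate,
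\[\Pb\big(\|b\|_{L^\infty(0,t_*)}\le\varepsilon(N+1)^{-\theta}\big)\ge e^{-CN^{2\theta}},\]
which corresponds to $\alpha\ge-CN^\theta$. Take $r=cN^{1/2}$ and recall that $\theta<1/2$. Outside an event of probability $Ce^{-cN}$, we obtain \eqref{input} for all parameters in $[N,N+1]$. Summing over integers gives $\Pb(\mathcal N_n>N)\le Ce^{-cN}$.

Let $M_n=\max\{\NN(\bu(nt_*)),\mathcal N_n\}$. Apply Proposition~\ref{diss} with every $N>M_n$. The solution exists on $[nt_*,(n+1)t_*]$ and satisfies $\|u\|_\infty^{(p+2)/2}\lesssim M_n$ there. Moreover $\NN(\bu((n+1)t_*))\le\lambda M_n$. By induction,
\begin{equation}\label{Mn}
M_n\le\lambda^n\NN(\bu_0)+\Xi_n,\qquad\Xi_n=\max_{j\le n}\lambda^{n-j}\mathcal N_j .
\end{equation}
A union bound shows that $\sup_n\E e^{2\eta\Xi_n}<\infty$ for small $\eta$. As $\lambda\le1/2$, the first estimate follows. On $[t,t+1]$, the function $A$ is bounded by a constant times the largest of three variables $M_n^{(p-2)/(p+2)}$. This exponent is less than $1$, which gives the second estimate.
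\end{proof}

\begin{lemma}[Irreducibility]\label{irr}
Given $M\ge1$, there is $n_0\ge1$ such that, for every $r>0$,
\[\inf_{\bu_0\in\mathcal K_M}\Pb(\|\bu(n_0t_*)-\bu_*\|<r)>0 .\]
\end{lemma}

\begin{proof}[\bf Proof]
Take $n_0t_*\ge\tau_M$. Every continuous input lies in the support of the law of $b$. So the probability is positive at each $\bu_0$, by Proposition~\ref{global} and continuous dependence. It is also lower semicontinuous on the compact set $\mathcal K_M$.
\end{proof}

\begin{lemma}[Regularity]\label{reg}
Let $\bu_0=0$. At time $2j$, the function $m\mp u$ is the sum of a Brownian motion of variance $2(1-\rho^{2j})T_\pm$ and a Lipschitz function. Any weak limit point of $\mathscr D(\bu(2j))$ in $X$, as $j\to\infty$, has a realization of the same form with variances $2T_\pm$.
\end{lemma}

\begin{proof}[\bf Proof]
Following a ray through two reflections, we get from \eqref{riem} and \eqref{bc}
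\begin{align*}
\phi_+(t+2,x)&=\rho\phi_+(t,x)+b_0'(t+2-x)+r_0b_1'(t+1-x)+g_+(x),\\
\phi_-(t+2,x)&=\rho\phi_-(t,x)+b_1'(t+1+x)+r_1b_0'(t+x)+g_-(x),
\end{align*}
where $\|g_\pm\|_\infty\le\sup_{[t,t+2]}\|V'(u)\|_\infty$. Iterate these identities, and use $\partial_x(m\mp u)=2\phi_\pm$ together with
\[c_0^2+r_0^2c_1^2=\tfrac12(1-\rho^2)T_+,\qquad c_1^2+r_1^2c_0^2=\tfrac12(1-\rho^2)T_- .\]
This proves the first assertion. By \eqref{moments} and $|\rho|<1$, the Lipschitz norms of the remainders have bounded expectations. Both summands are therefore tight in $C[0,1]$. We pass to a joint limit in law, and the remainder stays Lipschitz by Fatou's lemma.
\end{proof}

\subsection{Coupling property via control}

\begin{lemma}\label{coup}
Let $\NN(\bu_0),\NN(\bu_0')<\infty$ and $d=\|\bu_0-\bu_0'\|$. There are a coupling $(\bu,\bu')$ of the two solutions and an event $\mathcal G$ such that, for all $t\ge0$,
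\[\Pb(\mathcal G^c)\le C_2\,d\,\LL(\bu_0),\qquad\E\big[\mathbf 1_{\mathcal G}\|\bu(t)-\bu'(t)\|^2\big]\le C_2\,d^2e^{-2\kappa_2t}\LL(\bu_0).\]
Here $C_2\ge1$ does not depend on the data. If $\rho=0$, then $\bu(t)=\bu'(t)$ on $\mathcal G$ for $t\ge4$.
\end{lemma}

\begin{proof}[\bf Proof]
Take $w,\xi$ from Theorem~\ref{stab}. By \eqref{moments},
\[\E\sup_{[t,t+1]}\big(|\xi|^2+\|\bw\|^2\big)\lesssim d^2e^{-2\kappa_2t}\LL(\bu_0).\]
In particular, $\Pb(\sup|w|>1)\le\E\sup|w|\lesssim d\,\LL(\bu_0)$.

Conditionally on $W_1$, the process $W_0$ is a Brownian motion, and $\xi$ is progressively measurable for its filtration. Let $\tilde b=(b_0+\int_0^t\xi,\ b_1)$. By Girsanov's theorem, in the form of \cite[Theorem A.2]{BKS}, the relative entropy of $\mathscr D(\tilde b)$ with respect to $\mathscr D(b)$ is at most $(2c_0^2)^{-1}\E\int_0^\infty|\xi|^2$. By Pinsker's inequality, their total variation distance is $O(d\,\LL(\bu_0))$.

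On an extension of the probability space, maximal coupling provides $\hat b$ with the law of $b$ and $\Pb(\hat b\ne\tilde b)\lesssim d\,\LL(\bu_0)$. Let $\bu'$ be the solution with data $\bu_0'$ and input $\hat b$. On the event $\mathcal G=\{\hat b=\tilde b,\ \sup|w|\le1\}$, we have $\bu'=\bu+\bw$ by Theorem~\ref{stab}(2).
\end{proof}

We take $P=P_{nt_*}$ with $n$ large, and
\[\dd(\bu,\bu')=\min\big\{1,\ 4C_2\|\bu-\bu'\|\min\{\LL(\bu),\LL(\bu')\}\big\}.\]
Both $\LL$ and $\dd$ are lower semicontinuous by Lemma~\ref{size}.

\begin{proof}[\bf Verification of hypotheses $(\mathbf L)$ and $(\mathbf C)$]
By \eqref{moments}, $P\LL\le(C\LL)^{1/2}\le\LL/8+K_0$, with $K_0$ independent of $n\ge1$. Next, suppose $\dd(\bu_0,\bu_0')<1$ and, by symmetry, $\LL(\bu_0)\le\LL(\bu_0')$. Lemma~\ref{coup}, \eqref{moments} and the Cauchy--Schwarz inequality give
\[\E\dd(\bu(nt_*),\bu'(nt_*))\le\big(C_2+Ce^{-\kappa_2nt_*}\big)d\,\LL(\bu_0).\]
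For large $n$, this is at most $2C_2d\,\LL(\bu_0)=\frac12\dd(\bu_0,\bu_0')$.
\end{proof}

\begin{proof}[\bf Verification of hypothesis $(\mathbf S)$]
Choose $M$ with $\{\LL\le8K_0\}\subset\mathcal K_M$, and put $r=(8C_2\LL(\bu_*))^{-1}$. By Lemma~\ref{irr}, \eqref{moments} and Chebyshev's inequality, there are $c>0$ and $M'$ such that
\[P_{n_0t_*}(\bu_0,\mathcal O)\ge c\quad\forall\,\bu_0\in\mathcal K_M,\qquad\text{where }\mathcal O=\mathcal K_{M'}\cap\{\|\bu-\bu_*\|<r\}.\]

Given two points of $\mathcal O$, couple each of their solutions to the solution from $\bu_*$. We do this by Lemma~\ref{coup}, with $\bu_*$ in the role of $\bu_0$, and glue the two couplings along that solution. With probability at least $3/4$, both good events occur. Their intersection contributes at most $C(M')e^{-\kappa_2n_1t_*}$ to the expectation of $\dd$ at time $n_1t_*$. So the two laws are at $\WW_\dd$-distance at most $1/2$ for all large $n_1$.

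Now apply \eqref{convex} to the independent coupling at time $n_0t_*$. This gives $(\mathbf S)$ with $q_0=1-c^2/2$, for all large $n=n_0+n_1$.
\end{proof}

\begin{proof}[\bf Proof of the Main Theorem]
Global well-posedness in $X^s$ follows from Lemmas~\ref{size} and~\ref{mom} and Section~\ref{S21}. Fix $n$ so that Proposition~\ref{harris} applies. Lemma~\ref{coup} also gives
\begin{equation}\label{lip}
|P_tf(\bu)-P_tf(\bu')|\le C\|f\|_L\,\dd(\bu,\bu'),\quad\forall t\ge0 .
\end{equation}

The measures $\delta_0P^j$ have bounded $\LL$-moments, and $\dd\ge\min\{1,\|\bu-\bu'\|\}$. By Proposition~\ref{harris}, they form a Cauchy sequence for $\|\cdot\|_L^*$. The limit $\mu$ satisfies $\int\LL\,d\mu<\infty$ by lower semicontinuity, and $\mu(X^s)=1$ by Lemma~\ref{reg}. By \eqref{lip}, $Pf$ is continuous on each compact set $\mathcal K_M$. The mass outside $\mathcal K_M$ is uniformly small for large $M$, so we may pass to the limit and get $\mu P=\mu$.

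Proposition~\ref{harris} now shows that $P^j(\bu_0,\cdot)\to\mu$ for every $\bu_0\in X^s$. Hence $\mu$ is the only $P$-invariant probability measure on $X^s$. Each $\mu P_t$ is also such a measure, so $\mu P_t=\mu$ for all $t$.

Finally, let $j_0=\lceil\log_2\NN(\bu_0)\rceil$. By \eqref{Mn}, $\E\LL(\bu(j_0t_*))\le C$. Proposition~\ref{harris} and \eqref{lip} then yield
\[\|\mathscr D(\bu(t))-\mu\|_L^*\le\min\{2,\ Ce^{-c(t-j_0t_*)}\}.\]
By Lemma~\ref{size}, $e^{cj_0t_*}\lesssim(1+\|\bu_0\|_{X^s})^{a}$ for some $a\ge1$. Since $\min\{2,y\}\le2y^{1/a}$ for $y\ge0$, we obtain \eqref{mix} with $\kappa=c/a$.
\end{proof}

\appendix

\section{Supplementary properties of the steady state}

\begin{proof}[\bf Proof of Proposition~\ref{structure}]
{\it Assertion (2).} A Lipschitz function does not affect quadratic variation, so the first claim follows from Lemma~\ref{reg}. Under a Gibbs measure, $m-u$ and $m+u$ have equal quadratic variations. The second claim therefore follows from
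\[T_+-T_-=\frac{(1-r_0^2)(1-r_1^2)}{1-\rho^2}(T_0-T_1).\]

\medskip
{\it Assertion (3).} The condition on $\gamma_i$ means that $\rho=0$. In that case, Lemma~\ref{coup} gives \eqref{lip} for $t\ge4$ and every bounded Borel $f$, with $\|f\|_\infty$ in place of $\|f\|_L$. The last step of the proof of the Main Theorem then works in total variation.

If $\rho\ne0$, Lemma~\ref{reg} shows that the quadratic variation of $m-u$ at time $2j$ differs from $2T_+$. So the total variation distance to $\mu$ is maximal at these times. It is non-increasing, hence maximal at all times.

\medskip
{\it Assertion (1).} Let $T_0=T_1=T$. By uniqueness, it suffices to show that the Gibbs measure is invariant.

Under $\nu_T$, the fields $\phi_\pm$ are independent white noises of intensity $T/2$. The free stochastic flow preserves their law, because $r_i^2T/2+c_i^2=T/2$. It also commutes with adding a constant to $u$. Hence it preserves $\nu_T$.

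Let $\tilde V$ be smooth, with bounded first and second derivatives and $\tilde V(a)\ge|a|-C$. Let $\Pi$ be the Neumann heat semigroup on $[0,1]$ at a small positive time. Put
\[\mathcal U(u)=\int_0^1\tilde V(\Pi u)\,dx,\qquad\tilde F(u)=\Pi\tilde V'(\Pi u),\qquad Q(\bu)=\int_0^1\tilde F(u)\,dm .\]
The last integral is defined by parts. Thus $Q$ is continuous on $X$ and $|Q(\bu)|\lesssim\|m\|_\infty$. Along free solutions, $\frac d{dt}\mathcal U(u)=Q(\bu)$ by \eqref{dal}.

Consider one step of a splitting scheme: run the free stochastic flow for a time $\sigma$, and then apply the map $J_\sigma$ that subtracts $\sigma\tilde F(u)$ from the velocity. By the Cameron--Martin formula in $m$ and the invariance of $\nu_T$, every Borel function $f$ with $|f|\le1$ satisfies
\[\int fe^{-\mathcal U/T}d\nu_T=\int\E\Big[f(J_\sigma\bu(\sigma))\exp\Big(-\frac{\mathcal U(u(\sigma))-\sigma Q(\bu(\sigma))+O(\sigma^2)}T\Big)\Big]\nu_T(d\bu_0),\]
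where $\bu$ is the free solution. The numerator equals $\mathcal U(u_0)+o(\sigma)$ pathwise, and the error is bounded by $C\sigma(1+\sup_{t\le1}\|m(t)\|_\infty)$. This supremum has Gaussian tails and does not depend on $u_0(0)$. By dominated convergence, one step changes the finite measure $e^{-\mathcal U/T}\nu_T$ by $o(\sigma)$ in total variation.

The scheme replaces the Duhamel integral by a Riemann sum, and $\tilde F$ is globally Lipschitz on $C[0,1]$. As $\sigma\to0$, it therefore converges pathwise to the solution with source $\tilde F(u)$. That equation thus preserves $e^{-\mathcal U/T}\nu_T$.

Now let $\Pi\to{\rm Id}$. Then let $\tilde V$ agree with $V$ on larger and larger intervals, keeping the same lower bound. The densities converge in $L^1(\nu_T)$ by dominated convergence. The solutions converge pathwise by Lemma~\ref{lin}(1) and Gronwall's inequality, since the solution of \eqref{eq} is bounded on finite time intervals. Hence the Gibbs measure is invariant for \eqref{eq}.
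\end{proof}

\end{document}
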